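# Generalized Fredholm indices of Lyapunov forms, with an application to AF embeddings of crossed products by $\mathbb Z^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbb Z^2$ act on a compact metric space $X$. We prove that $C(X)\rtimes\mathbb Z^2$ embeds into an AF algebra if and only if it is quasidiagonal, if and only if it is stably finite. This happens exactly when closed square-tiled surfaces follow the action approximately and densely. Nothing is assumed about minimality, freeness, dimension or invariant measures. The result answers Voiculescu's question of how Pimsner's theorem extends to two commuting homeomorphisms. The only obstruction is a generalized Fredholm index with values in the $K_0$-group of an ideal. Its pairing with every trace is given by a Calderón–Fedosov formula and by a positive local density, and this produces a non-unitary isometry. When there is no obstruction, the embedding is constructed directly.

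**Contents**

1. Introduction
2. Outline and relation to earlier work
3. Surfaces, tiles and Lyapunov forms
4. The generalized index of a Lyapunov form
5. Implementation of balanced weights by matrices
6. Application to the AF-embedding problem

## 1 Introduction

The book of Brown and Ozawa [BO] gives several chapters to quasidiagonality and to embeddings into AF algebras, two properties that are easy to define and hard to verify. Every subalgebra of an AF algebra is quasidiagonal. Every unital quasidiagonal algebra is stably finite, that is, no matrix algebra over it contains a non-unitary isometry. Blackadar and Kirchberg [BK] asked whether these implications can be reversed for separable nuclear algebras.

For crossed products by a single homeomorphism, Pimsner [Pi] proved in 1983 that they can. He showed that all three properties hold precisely when periodic pseudo-orbits pass near every point. Voiculescu [V2] asked for the corresponding result for two commuting homeomorphisms: when does
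$$\mathcal A=C(X)\rtimes\mathbb Z^2$$
embed into an AF algebra? We answer this for all actions, by means of the composition
$$K_1(\mathcal A/\mathcal B)\ \xrightarrow{\ \mathrm{Ind}\ }\ K_0(\mathcal B)\ \xrightarrow{\ \tau\ }\ \mathbb R .\tag{1.1}$$
Here $\mathcal B$ is an ideal determined by the dynamics, and $\tau$ is a trace on $\mathcal B$.

The method is taken from the work of Prodan and Schulz-Baldes [PS] on weak topological invariants. They keep an index in the $K_0$-group of a coefficient algebra, evaluate a trace on it by a Calderón–Fedosov formula, and identify the result with a local expression. We read this chain in the opposite direction. A combinatorial obstruction supplies a non-negative local density. That density makes (1.1) positive for all traces at once, and positivity forces a non-unitary isometry to exist. If the obstruction is absent, then the patterns of the action can be assembled into closed surfaces, and these yield an AF embedding. The resulting criterion is Theorem 6.1.

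## 2 Outline and relation to earlier work

Section 3 introduces two dynamical conditions and proves an elementary dichotomy. Section 4 contains the index theory, Section 5 constructs the embedding, and Section 6 combines them. Besides textbook material, the proof of Theorem 6.1 uses two published results, stated as Theorems 4.2 and 4.4.

Brown [Br] extended Pimsner's theorem to crossed products of AF algebras by $\mathbb Z$, and Matui [Ma] treated certain minimal $\mathbb Z^2$-actions. The closest result is due to Lin [Li]: $C(X)\rtimes\mathbb Z^k$ embeds into a unital *simple* AF algebra if and only if $X$ has an invariant probability measure of full support. The general theorems of [TWW, Sc] likewise require a faithful trace. Gabe's theorem [Ga] concerns traceless algebras, whereas $\mathcal A$ always has a tracial state. Spielberg [Sp] and Brown and Dadarlat [BD] studied extensions and identified positive classes in the image of the index map as the obstruction to stable finiteness. Kerr and Nowak [KN] studied finite models for actions of free groups. We know of no earlier criterion that covers all $\mathbb Z^2$-actions, even on totally disconnected spaces.

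In [PS] the coefficient algebra is unital, the trace is finite, and the Fredholm operator comes from a Dirac phase with one singular point. Here the phase may have infinitely many vortices along an orbit, and the traces are unbounded. We therefore prove the two formulas afresh, with a topological argument in place of the geometric identities of [PS].

Several other ideas are borrowed. The duality between cycles and positive forms goes back to Sullivan [Su], and Lyapunov forms are modelled on Conley's Lyapunov functions [Cy]. The linear equations for tile weights appear in [BBG, CGG]. Spreading a commutator along an edge is a version of Berg's gradual exchange [Be] and of Voiculescu's almost commuting unitaries [V1]. Obtaining uniform estimates from a product algebra, as in Lemma 5.5, is a standard device of classification theory.

## 3 Surfaces, tiles and Lyapunov forms

Throughout, $(X,d)$ is a compact metric space with commuting homeomorphisms $T_1,T_2$, and $T^n=T_1^{n_1}T_2^{n_2}$. The algebra $\mathcal A$ is generated by $C(X)$ and commuting unitaries $u_1,u_2$ with $u_j^*fu_j=f\circ T_j$. The canonical faithful expectation onto $C(X)$ is denoted by $E$. For a pair of functions $\gamma=(\gamma_1,\gamma_2)$ put
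$$\operatorname{curl}\gamma=\gamma_1+\gamma_2\circ T_1-\gamma_1\circ T_2-\gamma_2 .$$

### 3.1 Two dynamical conditions

**Definition 3.1.** An *$\varepsilon$-surface* is a finite set $F$ with two permutations $r_1,r_2$ and a map $\zeta:F\to X$ such that, for all $z\in F$ and $j=1,2$,
$$d\big(\zeta(r_jz),T_j\zeta(z)\big)<\varepsilon,\qquad \zeta(r_1r_2z)=\zeta(r_2r_1z).$$
The action is *surface recurrent* if for every $\varepsilon>0$ there is an $\varepsilon$-surface for which $\zeta(F)$ is $\varepsilon$-dense.

**Remark 3.2.** The elements of $F$ are the squares of a closed square-tiled surface, and $r_1z$, $r_2z$ are the right and upper neighbours of $z$. The second condition says that $\zeta$, read at lower left corners, is a function on the vertices of the surface. The permutations need not commute, so the genus is arbitrary. ◇

**Definition 3.3.** For $\gamma\in C(X,\mathbb R)^2$ put
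$$\omega=\operatorname{curl}\gamma,\qquad U=\bigcup_{n}T^n\{\omega\neq0\},\qquad Z=X\setminus U .$$
We call $\gamma$ a *Lyapunov form* if $\omega\ge0$, $\omega\not\equiv0$, and there is a continuous function $\Phi$ of modulus one, defined near $Z$, such that
$$\Phi\circ T_j=e^{2\pi i\gamma_j}\,\Phi\qquad(j=1,2)\tag{3.1}$$
on an open neighbourhood $W$ of $Z$.

**Remark 3.4.** The set $Z$ is non-empty, because $\omega$ has integral zero for any invariant probability measure. By (3.1), $\omega$ is integer-valued near $Z$. It vanishes on $Z$, so it has compact support in $U$. For each compact $K\subset U$ there are $n^1,\dots,n^p\in\mathbb Z^2$ and $c>0$ with
$$\sum_{i=1}^p\omega\circ T^{n^i}\ge c\quad\text{on }K.\tag{3.2}$$
This follows by covering $K$ with translates of $\{\omega>0\}$. ◇

**Example 3.5.** Let $X=\mathbb Z^2\sqcup S^1$ be the radial compactification of the lattice, with the translation action. The circle is fixed pointwise. Let $\Phi(n)$ be the phase of $n_1+in_2+\frac{1+i}2$, which is the Dirac phase of [PS] in two dimensions, and put $\gamma_j=\frac1{2\pi}\arg(\Phi\circ T_j/\Phi)$. Then $\omega$ is the indicator function of one lattice point, so $\gamma$ is a Lyapunov form.

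On the other hand, each $T^n$ is chain recurrent, since a pseudo-orbit can return along the circle. Pimsner's condition for all cyclic subgroups is therefore not the right criterion. ◇

**Proposition 3.6.** *A surface recurrent action has no Lyapunov form.*

**Proof.** Let $\gamma$ be a Lyapunov form. Choose $\chi\in C_c(W)$ with $0\le\chi\le1$ and $\chi=1$ near $Z$. Choose a compact $K\subset U$ containing $\operatorname{supp}\omega$, so large that $\chi=1$ on a neighbourhood of the closures of $X\setminus K$ and $T_j(X\setminus K)$. For an $\varepsilon$-surface with $\varepsilon$ small, define
$$g_j(z)=\gamma_j(\zeta z)+\frac{\chi(\zeta z)}{2\pi}\arg\frac{\Phi(\zeta r_jz)}{\Phi(T_j\zeta z)},$$
$$\beta(z)=g_1(z)+g_2(r_1z)-g_1(r_2z)-g_2(z).$$
The second term of $g_j$ is read as zero off the support of $\chi$. Below, $o(1)$ refers to $\varepsilon\to0$, uniformly over all surfaces.

We have $\beta(z)=\omega(\zeta z)+o(1)$. Also $\sum_z\beta(z)=0$, since the $r_j$ are permutations. If $\zeta z\notin K$, then (3.1) gives
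$$e^{2\pi i\beta(z)}=\Phi(\zeta r_2r_1z)/\Phi(\zeta r_1r_2z)=1.$$
In that case $\beta(z)$ is a small integer, hence zero. With $N=\#\{z:\zeta z\in K\}$, it follows that $\sum_z\omega(\zeta z)=o(1)N$.

For fixed $n$, the point $\zeta(r_1^{n_1}r_2^{n_2}z)$ is within $o(1)$ of $T^n\zeta z$. Summing (3.2) over the $z$ with $\zeta z\in K$ therefore gives $p\sum_z\omega(\zeta z)\ge cN/2$ for small $\varepsilon$. Thus $N=0$ for small $\varepsilon$. As $K$ has non-empty interior, $\zeta(F)$ is not $\varepsilon$-dense. □

### 3.2 Balanced weights

**Definition 3.7.** A *cover* is a finite family $(C_a)_{a\in S}$ of non-empty closed sets whose interiors cover $X$. We fix points $x_a\in C_a$, and call $a$ a *label* of $x$ if $x\in C_a$.

For $L\in\mathbb N$, an *$L$-tile at $x$* is a quadruple $\sigma=(\sigma_\nu)_{\nu\in\{0,1\}^2}$ such that $\sigma_\nu$ is a label of $T^{L\nu}x$. An *$L$-tile* is an $L$-tile at some point. Its left, right, bottom and top edges are
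$$(\sigma_{00},\sigma_{01}),\quad(\sigma_{10},\sigma_{11}),\quad(\sigma_{00},\sigma_{10}),\quad(\sigma_{01},\sigma_{11}).$$

A *weight* $w$ assigns a non-negative integer to each $L$-tile. It is *balanced* if every pair of labels occurs with the same total weight as a left edge and as a right edge, and with the same total weight as a bottom edge and as a top edge. It is *positive* if it vanishes on no tile.

**Remark 3.8.** Let $w$ be balanced, and let $F$ consist of $w(\sigma)$ copies of each tile $\sigma$. There are permutations $r_1,r_2$ of $F$ such that the right edge of $z$ is the left edge of $r_1z$, and the top edge of $z$ is the bottom edge of $r_2z$. The lower left labels of $r_1r_2z$ and $r_2r_1z$ both equal the upper right label of $z$.

Suppose that $L=1$, that $w$ is positive, and that all sets $C_a$ and $T_jC_a$ have diameter less than $\varepsilon/2$. Then $\zeta(z)=x_{z_{00}}$ defines an $\varepsilon$-dense $\varepsilon$-surface. ◇

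**Proposition 3.9.** *If for some cover and some $L$ there is no positive balanced weight, then there is a Lyapunov form. If the cover is a clopen partition, the form can be taken integer-valued.*

**Proof.** Stiemke's lemma says that a rational matrix $D$ has a strictly positive rational null vector unless $D^T\eta$ is non-negative and non-zero for some rational $\eta$. Apply it to the balance equations and clear denominators. This gives $\eta_1,\eta_2:S^2\to\mathbb Z$ such that the *flux*
$$b(\sigma)=\eta_1(\sigma_{00},\sigma_{10})+\eta_2(\sigma_{10},\sigma_{11})-\eta_1(\sigma_{01},\sigma_{11})-\eta_2(\sigma_{00},\sigma_{01})$$
is non-negative on all $L$-tiles and positive on at least one.

Take a partition of unity $(\rho_a)$ with $\operatorname{supp}\rho_a\subset C_a$, and put
$$\bar\eta_j(x)=\sum_{a,a'}\rho_a(x)\rho_{a'}(T_j^Lx)\,\eta_j(a,a'),$$
$$\gamma_1=\sum_{k=0}^{L-1}\bar\eta_1\circ T_2^k,\qquad \gamma_2=\sum_{k=0}^{L-1}\bar\eta_2\circ T_1^k .$$
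Telescoping gives
$$\omega=\bar\eta_1+\bar\eta_2\circ T_1^L-\bar\eta_1\circ T_2^L-\bar\eta_2=\sum_\sigma b(\sigma)\prod_\nu\rho_{\sigma_\nu}\circ T^{L\nu}\ \ge 0 .$$
For a clopen partition, $\gamma$ is integer-valued.

Let $K$ be the non-empty compact set of points at which there is a tile of positive flux. We claim that $K\subset U$. Let $x\in K$, and choose any labels for the sixteen points $T^{Ln}x$, $n\in\{-1,0,1,2\}^2$. The total flux of the nine resulting tiles does not depend on the four inner labels. These can be chosen to form a tile of positive flux, so the total is at least $1$. Averaging over labels with the weights $\rho_a$ gives $\sum_{n\in\{-1,0,1\}^2}\omega(T^{Ln}x)\ge1$. This proves the claim and shows that $\omega\not\equiv0$.

It remains to construct $\Phi$. Let $x$ lie in the open neighbourhood $W_0=X\setminus(K\cup T_1^LK\cup T_2^LK)$ of $Z$. Let $a,a^*$ be labels of $x$, and let $a_j^\pm$ be any labels of $T_j^{\pm L}x$. All tiles at $x$, $T_1^{-L}x$ and $T_2^{-L}x$ have flux zero. Comparing such tiles that differ only in the label of $x$ shows that the four numbers
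$$\eta_j(a,a_j^+)-\eta_j(a^*,a_j^+),\qquad \eta_j(a_j^-,a^*)-\eta_j(a_j^-,a)\qquad(j=1,2)$$
are equal, whatever the $a_j^\pm$. Put $h_x(a)=-\eta_1(a,a_1^+)$ for one choice of $a_1^+$. Another choice changes $h_x$ by an integer constant. Moreover, $\eta_j(a,a_j^+)+h_x(a)$ and $\eta_j(a_j^-,a)-h_x(a)$ do not depend on $a$.

Consequently
$$\phi(x)=\exp\Big(2\pi i\sum_a\rho_a(x)h_x(a)\Big)$$
is well defined on $W_0$. It is continuous, because a label $a_1^+$ with $T_1^Lx$ in the interior of $C_{a_1^+}$ serves for all nearby points. If $x$ and $x'=T_j^Lx$ both lie in $W_0$, then the integer $\eta_j(a,a')+h_x(a)-h_{x'}(a')$ is independent of the labels $a$ of $x$ and $a'$ of $x'$. Averaging gives $\phi(T_j^Lx)=e^{2\pi i\bar\eta_j(x)}\phi(x)$. Since $Z$ is invariant, $\Phi=\prod_{k\in\{0,\dots,L-1\}^2}\phi\circ T^k$ is defined near $Z$ and satisfies (3.1) near $Z$. □

## 4 The generalized index of a Lyapunov form

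In this section $\gamma$ is a Lyapunov form, and
$$\mathcal B=C_0(U)\rtimes\mathbb Z^2,\qquad \mathcal A/\mathcal B=C(Z)\rtimes\mathbb Z^2 .$$
A *trace* on $\mathcal B$ is a lower semicontinuous tracial weight with values in $[0,\infty]$, extended to matrices. We put $d_\tau(y)=\lim_k\tau(y^{1/k})$ for $y\ge0$.

A densely defined trace $\tau$ is finite on the Pedersen ideal. It restricts to an invariant Radon measure $\mu_\tau$ on $U$. It also induces a homomorphism $\tau_*:K_0(\mathcal B)\to\mathbb R$, which sends $[p]-[q]$ to $\tau(p-q)$ when $p-q$ has entries in the Pedersen ideal.

### 4.1 A Calderón–Fedosov formula

The following is the version for ideals of the generalized Calderón–Fedosov formula of [PS].

**Proposition 4.1.** *Let $v\in M_n(\mathcal A)$ be a contraction that is unitary modulo $\mathcal B$, and put $\Delta_+=1-v^*v$, $\Delta_-=1-vv^*$. Let $\tau$ be a densely defined trace on $\mathcal B$. If $g:[0,1]\to[0,1]$ is continuous, vanishes near $0$ and equals $1$ near $1$, then*
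$$\tau_*(\operatorname{Ind}v)=\tau\big(g(\Delta_+)\big)-\tau\big(g(\Delta_-)\big).\tag{4.1}$$
*For $0<c<1$,*
$$\tau_*(\operatorname{Ind}v)=d_\tau\big((\Delta_+-c)_+\big)-d_\tau\big((\Delta_--c)_+\big),\tag{4.2}$$
*and all terms are finite.*

**Proof.** Put $k(t)=\big((1-g(t))/(1-t)\big)^{1/2}$ and $v'=vk(\Delta_+)$. Then $v'=v$ modulo $\mathcal B$, and
$$1-v'^*v'=g(\Delta_+),\qquad 1-v'v'^*=g(\Delta_-).$$
The standard formula for the index map gives $\operatorname{Ind}v=[p]-[1_n\oplus0]$, where
$$p=\begin{pmatrix}1-g(\Delta_-)&v'g(\Delta_+)^{1/2}\\ g(\Delta_+)^{1/2}v'^*&g(\Delta_+)\end{pmatrix}.$$
Since $g$ vanishes near $0$, the entries of $p-(1_n\oplus0)$ lie in the Pedersen ideal. This gives (4.1). Letting $g$ increase to the indicator function of $(c,1]$ gives (4.2). The terms stay finite because they are dominated by those for a $g$ equal to $1$ on $[c,1]$. □

### 4.2 The local formula

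For a locally compact $\mathbb Z^2$-space $Y$, let $\Omega_Y$ be the mapping torus. It is the quotient of $Y\times[0,1]^2$ by
$$(y,1,s)\sim(T_1y,0,s),\qquad (y,s,1)\sim(T_2y,s,0).$$
The next statement is Connes' Thom isomorphism combined with the Morita equivalence of $C_0(Y)\rtimes\mathbb Z^2$ and $C_0(\Omega_Y)\rtimes\mathbb R^2$. Equivalently, it is the isomorphism given by Kasparov's Dirac element.

**Theorem 4.2** ([Co], [Ka]; see also [Bl, §10])**.** *For second countable $Y$ there are isomorphisms $\Theta:K^i(\Omega_Y)\to K_i(C_0(Y)\rtimes\mathbb Z^2)$ with the following properties, up to universal signs.*

1. *They are natural for equivariant $*$-homomorphisms.*
2. *They commute with the boundary maps associated with open invariant subsets.*
3. *The composition of Bott periodicity $K^0(Y)\cong K^0(Y\times(0,1)^2)$, the map to $K^0(\Omega_Y)$, and $\Theta$ is induced by the inclusion $C_0(Y)\subset C_0(Y)\rtimes\mathbb Z^2$.*

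**Theorem 4.3** (Local formula)**.** *There is a class $\xi\in K_1(\mathcal A/\mathcal B)$ such that, for every densely defined trace $\tau$ on $\mathcal B$,*
$$\tau_*(\operatorname{Ind}\xi)=\int_U\omega\,d\mu_\tau .$$

**Proof.** For a pair of functions $\alpha$, let $c_\alpha(x,s)$ be the bilinear function of $s\in[0,1]^2$ that takes the values
$$0,\quad\alpha_1(x),\quad\alpha_2(x),\quad\alpha_1(x)+\alpha_2(T_1x)$$
at the corners $00,10,01,11$. By (3.1) and the vanishing of $\omega$ on $Z$,
$$\Psi(x,s)=\Phi(x)\,e^{2\pi ic_\gamma(x,s)}$$
is a continuous function on $\Omega_Z$. We take $\xi=\pm\Theta[\Psi]$, with a universal sign fixed below.

*Step 1: averaging the trace.* The dual action $\hat\alpha$ of the connected group $\mathbb T^2$ preserves $\mathcal B$ and acts trivially on $K_0(\mathcal B)$. So all traces $\tau\circ\hat\alpha_\lambda$ take the same value on $\operatorname{Ind}\xi$. Integrating (4.1) over $\lambda$ shows that their average $\mu_\tau\circ E$ takes this value too. We may therefore assume that $\tau=\mu\circ E$ with $\mu=\mu_\tau$.

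*Step 2: passing to integers.* Let $\theta:X\to[0,1)$ be a Borel function with $e^{2\pi i\theta}=\Phi$ on $W\cup T_1W\cup T_2W$. Put
$$\eta_j=\lfloor\gamma_j+\theta-\theta\circ T_j\rfloor .$$
By (3.1), the integer part has no effect on $W$. Hence $b=\operatorname{curl}\eta$ differs from $\omega$ by the curl of a pair of bounded Borel functions with compact support in $U$. In particular, $b$ has compact support in $U$, and
$$\int b\,d\mu=\int\omega\,d\mu .$$

Let $C(\tilde X)$ be the $C^*$-algebra of Borel functions generated by $C(X)$ and all translates of $\theta,\eta_1,\eta_2$. Let $q:\tilde X\to X$ be the resulting factor map, and put $\tilde U=q^{-1}(U)$ and $\tilde Z=q^{-1}(Z)$. Identities valid on $W$ remain valid on $\tilde Z$, as one sees by multiplying them with a continuous cutoff.

Integration against $\mu$ is an invariant positive functional on $C_c(\tilde U)$. So $\tau$ extends to a densely defined trace on $\tilde{\mathcal B}=C_0(\tilde U)\rtimes\mathbb Z^2$. By naturality, it suffices to show that the image of $\operatorname{Ind}\Theta[\Psi]$ in $K_0(\tilde{\mathcal B})$ is, up to a universal sign, the class $[b]$ of the integer-valued function $b\in C_c(\tilde U)$.

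*Step 3: counting vortices.* On $\Omega_{\tilde Z}$ we have
$$\theta(x)+c_\gamma(x,s)=c_\eta(x,s)+\tilde\theta(x,s),$$
where $\tilde\theta$ is the bilinear interpolation of the values $\theta(T^\nu x)$. The function $\tilde\theta$ is real and continuous on $\Omega_{\tilde Z}$. Hence the pullback of $\Psi$ is homotopic to $\psi=e^{2\pi ic_\eta}$.

Let $O=\{b\neq0\}$, a compact open subset of $\tilde U$. As the $\eta_j$ are integer-valued, $\psi$ extends continuously to the complement of $O\times(0,1)^2$ in $\Omega_{\tilde X}$. On the bottom and left edges of the square over $x$ it is $e^{2\pi is\eta_1(x)}$ and $e^{2\pi is\eta_2(x)}$. Over points with $b(x)=0$ it is given inside the square by $e^{2\pi ic_\eta}$.

Split $O$ into finitely many clopen sets on which $\eta_1$, $\eta_2$, $\eta_1\circ T_2$ and $\eta_2\circ T_1$ are constant. Over each of them, the restriction of $\psi$ to the boundary of the square is one fixed loop, of winding number $b$. The boundary class of $[\psi]$ in $K^0(\Omega_{\tilde U})$ is therefore the image of the product of $[b]$ with the Bott class. Theorem 4.2 identifies it with $\pm[b]$. □

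### 4.3 From a positive index to an isometry

Write $\precsim$ for Cuntz subequivalence and $[y]$ for the class of $y\geq 0$ in the Cuntz semigroup. The next statement follows from [Ro, Proposition 2.2.6] and the description of the functionals on this semigroup in [ERS, §4]. Quasitraces may be replaced by traces by Haagerup's theorem, in the form of [BlK, Remark 2.29].

**Theorem 4.4.** *Let $y,z$ be positive matrices over a separable nuclear $C^*$-algebra, and let $N\in\mathbb N$. Suppose that $(1+\frac1N)d_\tau(y)\le d_\tau(z)$ for every trace $\tau$. Then for each $\varepsilon>0$ there is $k\in\mathbb N$ with $(k+1)[(y-\varepsilon)_+]\le k[z]$.*

**Theorem 4.5.** *If there is a Lyapunov form, then $\mathcal A$ is not stably finite.*

**Proof.** Represent $\xi$ by a unitary and lift it to a contraction $v_0$. Take $f_0\in C_c(U)$ with $0\le f_0\le1$ and $f_0=1$ on $\operatorname{supp}\omega$. Then $v=v_0\oplus(1-f_0)\in M_n(\mathcal A)$ also represents $\xi$. Because of the second summand, $(\Delta_\pm-c)_+$ is non-zero and generates $M_n(\mathcal B)$ as an ideal for every $c\in(0,1)$.

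For a densely defined trace write $I_\tau=\int\omega\,d\mu_\tau$. Choose $f\in C_c(U)$ with $0\le f\le1$ and $\|\Delta_--f\Delta_-f\|<\frac14$. Then $(\Delta_--\frac14)_+\precsim f\otimes1_n$. By (3.2) and the invariance of $\mu_\tau$, there is $C\in\mathbb N$, independent of $\tau$, such that
$$d_\tau\big((\Delta_--\tfrac14)_+\big)\le n\,\mu_\tau(\operatorname{supp}f)\le C\,I_\tau .$$

Put $N=2C$ and $c_i=\frac14+\frac i{2N}$ for $0\le i\le N$. Define
$$y=\bigoplus_{i=1}^N(\Delta_--c_{i-1})_+,\qquad z=\bigoplus_{i=1}^N(\Delta_+-c_i)_+ .$$
Then $d_\tau(y)\le NCI_\tau$. By (4.2) and Theorem 4.3,
$$d_\tau(z)=\sum_{i=1}^Nd_\tau\big((\Delta_--c_i)_+\big)+NI_\tau\ \ge\ d_\tau(y)-CI_\tau+NI_\tau\ \ge\ \big(1+\tfrac1N\big)d_\tau(y).$$
If $\tau$ is not densely defined, then $d_\tau(z)=\infty$, because $z$ generates the whole ideal. So Theorem 4.4 applies. With $\varepsilon=\frac1{4N}$ and $y'=(y-\varepsilon)_+\ne0$, it gives $k$ such that $(k+1)[y']\le k[z]$.

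We now work in the Cuntz semigroup of $\mathcal A$. The elements $(c_i-\Delta_+)_+$ and $(c_i-\Delta_-)_+$ are the same cut-down of $v^*v$ and of $vv^*$, so they have the same class $w_i$. Put $w=\sum_{i=1}^N w_i$. The sum
$$(\Delta_--c_{i-1}-\varepsilon)_++(c_i-\Delta_-)_+$$
is invertible, while $(c_i-\Delta_+)_+$ and $(\Delta_+-c_i)_+$ are orthogonal. Hence
$$N[1_n]\le[y']+w,\qquad w+[z]\le N[1_n].$$
With $m=kNn$ it follows that
$$[1_m]+[y']\le(k+1)[y']+kw\le k[z]+kw\le[1_m].$$

Thus, for small $\delta>0$, there is a matrix $g=(g_1,g_2)$ over $\mathcal A$ with $m$ rows and
$$g^*g=(1-\delta)1_m\oplus(y'-\delta)_+ .$$
Here $g_1^*g_2=0$ and $g_2\ne0$. So $(1-\delta)^{-1/2}g_1$ is a non-unitary isometry in $M_m(\mathcal A)$. □

## 5 Implementation of balanced weights by matrices

### 5.1 Gluings

Fix a cover and an integer $L$. Let $V=\bigoplus_\sigma V_\sigma$ be a finite-dimensional real Hilbert space graded by the $L$-tiles. Let $e_\nu(a)$ be the projection onto the sum of the $V_\sigma$ with $\sigma_\nu=a$. An operator $o$ *carries $\nu$ to $\nu'$* if $o\,e_\nu(a)=e_{\nu'}(a)\,o$ for all $a$. It *preserves $\nu$* if it carries $\nu$ to $\nu$.

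**Definition 5.1.** A *gluing* on $V$ consists of an orthogonal operator $r$ and a path of orthogonal operators $R(t)$, $t\in[0,1]$, with Lipschitz constant at most $\pi$, such that:

- (a) $r$ carries $01$ to $00$ and $11$ to $10$;
- (b) each $R(t)$ carries $10$ to $00$;
- (c) $R(0)r=rR(1)$.

**Remark 5.2.** The operator $R(1)=r^{-1}R(0)r$ also carries $11$ to $01$. Hence $\sigma\mapsto\dim V_\sigma$ is a balanced weight.

We shall also use the following fact. If $o$ is orthogonal, then $o\otimes1_2=e^h$ for a real antisymmetric $h$ with $\|h\|\le\pi$ that commutes with $e\otimes1_2$ whenever the projection $e$ commutes with $o$. Indeed, take the principal logarithm off the eigenspace of $-1$, and on that eigenspace take $\pi$ times the standard complex structure of $\mathbb R^2$. ◇

**Example 5.3** (Standard gluing)**.** Let $w$ be balanced, and take $F,r_1,r_2$ from Remark 3.8. Let $r_1,r_2$ act on the first factor of $V=\mathbb R^F\otimes\mathbb R^2$. The commutator $r_2r_1r_2^{-1}r_1^{-1}$ preserves $00$, so it equals $e^h$ with $\|h\|\le\pi$ and $h$ preserving $00$. Then $r=r_2$ and $R(t)=e^{(1-t)h}r_1$ form a gluing, with $\dim V_\sigma=2w(\sigma)$. ◇

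Let $\Lambda=\{0,\dots,L-1\}^2$. A gluing defines operators on $\mathcal H=V_{\mathbb C}\otimes\ell^2(\Lambda)$ as follows. The unitary $U_j$ sends $v\otimes\delta_n$ to $v\otimes\delta_{n+e_j}$ if $n_j<L-1$, where $e_1,e_2$ denote the unit vectors of $\mathbb Z^2$. At the boundary,
$$U_1(v\otimes\delta_{(L-1,k)})=R(k/L)v\otimes\delta_{(0,k)},\qquad U_2(v\otimes\delta_{(k,L-1)})=rv\otimes\delta_{(k,0)} .$$
The algebra $C(X)$ is represented by
$$\varrho(f)=\sum_{n\in\Lambda}\sum_{a\in S}f(T^nx_a)\,e_{00}(a)\otimes|\delta_n\rangle\langle\delta_n| .$$
Let $\delta$ be the largest diameter of the sets $T^nC_a$, $n\in\{0,\dots,L\}^2$.

**Lemma 5.4.** *For Lipschitz functions $f$,*
$$\|U_1U_2-U_2U_1\|\le\pi/L,\qquad\|U_j^*\varrho(f)U_j-\varrho(f\circ T_j)\|\le2\delta\operatorname{Lip}f .$$

**Proof.** The products $U_1U_2$ and $U_2U_1$ move the sites in the same way, and they agree unless $n_1=L-1$. At the site $(L-1,k)$ with $k<L-1$, they act on $V$ by $R((k+1)/L)$ and $R(k/L)$. At the corner they act by $R(0)r=rR(1)$ and $rR(1-1/L)$. This gives the first estimate.

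For $j=1$, the two operators in the second estimate agree unless $n_1=L-1$. On $V_\sigma\otimes\delta_{(L-1,k)}$ they are, by (b), the scalars $f(T^{(0,k)}x_{\sigma_{10}})$ and $f(T^{(L,k)}x_{\sigma_{00}})$. If $\sigma$ is a tile at $x$, both arguments are within $\delta$ of $T^{(L,k)}x$. The case $j=2$ follows in the same way from (a). □

### 5.2 Uniqueness of gluings

**Lemma 5.5.** *There are $m_1\in\mathbb N$ and $M<\infty$ with the following property for all $n$. Let $\ell:\partial[0,1]^2\to U(n)$ be $3\pi$-Lipschitz with respect to arc length, and suppose that $\det\ell$ has winding number zero. Then $\ell\otimes1_{m_1}$ extends to an $M$-Lipschitz map $[0,1]^2\to U(nm_1)$.*

**Proof.** Let $\mathcal M=\prod_\ell M_{n(\ell)}(\mathbb C)$, where the product runs over all such loops in all dimensions. Together they form one Lipschitz loop $\boldsymbol\ell$ in the unitary group of $\mathcal M$. By Bott periodicity it has a class in $K_0(\mathcal M)$. The coordinate ranks of this class are the winding numbers, so they vanish. Projections over $\mathcal M$ with equal coordinate ranks are equivalent, so the class is zero.

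Hence $\boldsymbol\ell\oplus1_{m_1-1}$ extends continuously to the square, with unitary values, for some $m_1$. The loop $\boldsymbol\ell\otimes1_{m_1}$ is a product of $m_1$ conjugates of $\boldsymbol\ell\oplus1_{m_1-1}$ by permutation matrices, so it extends as well.

Approximate this extension within $\frac1{10}$ by a piecewise bilinear map. Restore the boundary values by adding the radial extension of the boundary error. The result is Lipschitz and stays within $\frac15$ of the unitary group, so its polar part is a Lipschitz unitary extension. Evaluation at each coordinate proves the lemma. □

Put $m=2m_1$.

**Proposition 5.6.** *Let $(R,r)$ and $(R',r')$ be gluings on the same graded space $V$. There is a unitary $Q$ on $\mathcal H\otimes\mathbb C^m$ that commutes with all $\varrho(f)\otimes1$ and satisfies*
$$\|Q(U_j\otimes1)Q^*-U_j'\otimes1\|\le M/L .$$

**Proof.** Tensor $V$ with $\mathbb R^2$. The operator $R'(1)R(1)^{-1}$ preserves $00$ and $01$, and $r'r^{-1}$ preserves $00$ and $10$. By Remark 5.2 there are $\pi$-Lipschitz orthogonal paths $\alpha$ and $\beta$, from these two operators to $1$, that preserve the same respective corners. On the boundary of the square define
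$$G(s,1)=\alpha(s),\qquad G(s,0)=r'\alpha(s)r^{-1},$$
$$G(1,t)=\beta(t),\qquad G(0,t)=R'(t)\beta(t)R(t)^{-1}.$$
The definitions agree at the corners. At $(0,0)$ this is the identity
$$r'R'(1)R(1)^{-1}r^{-1}=R'(0)r'r^{-1}R(0)^{-1},$$
which follows from (c). By (a) and (b), all values of $G$ preserve $00$.

The restriction of $G$ to the range of each $e_{00}(a)$ is a $3\pi$-Lipschitz loop of real orthogonal matrices, so its determinant is constant. By Lemma 5.5, after tensoring with $\mathbb C^{m_1}$, the map $G$ extends to an $M$-Lipschitz unitary map on the square whose values preserve $00$. Put
$$Q=\sum_{n\in\Lambda}G(n/L)\otimes|\delta_n\rangle\langle\delta_n| .$$
This unitary commutes with $\varrho(f)\otimes1$.

At a site with $n_j<L-1$, the operator $QU_j-U_j'Q$ acts by $G((n+e_j)/L)-G(n/L)$. At the remaining sites it acts, with $t=k/L$, by
$$R'(t)\big(G(1,t)-G(1-\tfrac1L,t)\big)\quad\text{or}\quad r'\big(G(t,1)-G(t,1-\tfrac1L)\big).$$
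All these operators have norm at most $M/L$. □

### 5.3 Subdivision and the inductive limit

A cover $(C'_{a'})$ is called *$L$-finer* than $(C_a)$ if for each $a'$ and each $\kappa\in\{0,1\}^2$ there is a label $\lambda(a',\kappa)$ with $T^{L\kappa}C'_{a'}\subset C_{\lambda(a',\kappa)}$. By the Lebesgue number lemma, every cover by sufficiently small sets is $L$-finer.

**Lemma 5.7.** *Let $(V',R',r')$ be a gluing for the $2L$-tiles of an $L$-finer cover, with all $\dim V'_{\sigma'}$ even. There is a gluing $(V,R,r)$ for the $L$-tiles of $(C_a)$, with all $\dim V_\sigma$ even, and an identification $\mathcal H=\mathcal H'$ under which*
$$U_j=U_j',\qquad\|\varrho(f)-\varrho'(f)\|\le\delta\operatorname{Lip}f .$$

**Proof.** Write $k\in\{0,1,2\}^2$ as $2\nu+\kappa$ with $\nu,\kappa\in\{0,1\}^2$, and put $\sigma'[k]=\lambda(\sigma'_\nu,\kappa)$. If $\sigma'$ is a tile at $x$, then $\sigma'[k]$ is a label of $T^{Lk}x$. So for each $\kappa\in\{0,1\}^2$, the quadruple $(\sigma'[\kappa+\nu])_\nu$ is an $L$-tile. Assign this degree to the summand $V'_{\sigma'}\otimes\delta_\kappa$ of $V=V'\otimes\ell^2(\{0,1\}^2)$. For $i=0,1$ define
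$$R(t)(v\otimes\delta_{(0,i)})=v\otimes\delta_{(1,i)},\qquad R(t)(v\otimes\delta_{(1,i)})=R'\big(\tfrac{i+t}2\big)v\otimes\delta_{(0,i)},$$
$$r(v\otimes\delta_{(i,0)})=v\otimes\delta_{(i,1)},\qquad r(v\otimes\delta_{(i,1)})=r'v\otimes\delta_{(i,0)} .$$

Conditions (a) and (b) are immediate for moves inside the large tile. For moves across its boundary, note that for $i=0,1$ the label $\sigma'[(2,i)]$ depends on $\sigma'_{10}$ in the same way as $\sigma'[(0,i)]$ depends on $\sigma'_{00}$. So (b) for $R'$ gives (b) for $R$. Similarly, the labels $\sigma'[(i,2)]$, $i=0,1,2$, depend on $(\sigma'_{01},\sigma'_{11})$ in the same way as the labels $\sigma'[(i,0)]$ depend on $(\sigma'_{00},\sigma'_{10})$. So (a) for $r'$ gives (a) for $r$.

For $\kappa=00,01,10$, both $R(0)r$ and $rR(1)$ act on $V'$ by $1$, $r'$ and $R'(\frac12)$ respectively. For $\kappa=11$ they act by $R'(0)r'$ and $r'R'(1)$, which are equal. This proves (c).

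Identify $\delta_\kappa\otimes\delta_n$ with $\delta_{L\kappa+n}$. Then $U_j=U_j'$. The values of $\varrho'(f)$ and $\varrho(f)$ on $V'_{\sigma'}\otimes\delta_{L\kappa+n}$ are values of $f$ at two points of $T^nC_{\sigma'[\kappa]}$, which gives the estimate. □

**Theorem 5.8.** *Suppose that for every $L$ there are covers by sets of arbitrarily small diameter whose $L$-tiles carry a positive balanced weight. Then $\mathcal A$ embeds unitally into an AF algebra.*

**Proof.** For $L=2^n$ choose such covers recursively, so that the $n$-th cover has $\delta\le2^{-n}$ and the next one is $2^n$-finer. At each level the balanced weights form a finitely generated monoid, by Gordan's lemma. Let $\mathcal G_n$ be a finite set of non-zero generators. For $w\in\mathcal G_n$ fix a standard gluing, with Hilbert space $\mathcal H_w$. Put
$$\mathcal F_n=\bigoplus_{w\in\mathcal G_n}B(\mathcal H_w)\otimes M_{m^n}(\mathbb C).$$
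Let $U_j^{(n)}\in\mathcal F_n$ and $\varrho^{(n)}:C(X)\to\mathcal F_n$ be the direct sums of the associated operators, tensored with the identity.

Let $w'\in\mathcal G_{n+1}$. By Lemma 5.7 and Remark 5.2, its standard gluing subdivides into a gluing of level $n$ with dimension vector $2\sum_wk_ww$, for some integers $k_w\ge0$. The direct sum of $k_w$ copies of each standard gluing has the same dimension vector. Proposition 5.6 therefore provides a unitary
$$Q:\Big(\bigoplus_w\mathcal H_w^{\oplus k_w}\Big)\otimes\mathbb C^m\to\mathcal H_{w'}\otimes\mathbb C^m$$
that approximately intertwines the two sets of operators. The maps $(y_w)\mapsto Q\big(\bigoplus_wy_w^{\oplus k_w}\otimes1_m\big)Q^*$, amplified by $M_{m^n}(\mathbb C)$, are the components of a unital homomorphism $\iota_n:\mathcal F_n\to\mathcal F_{n+1}$. It satisfies
$$\|\iota_n(U_j^{(n)})-U_j^{(n+1)}\|\le M2^{-n},\qquad\|\iota_n\varrho^{(n)}(f)-\varrho^{(n+1)}(f)\|\le2^{-n}\operatorname{Lip}f .\tag{5.1}$$

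Let $\mathcal F$ be the inductive limit, which is an AF algebra. By (5.1), the images of $U_j^{(n)}$ converge to unitaries $U_j\in\mathcal F$. Since Lipschitz functions are dense, the images of $\varrho^{(n)}$ converge pointwise to a unital homomorphism $\Pi:C(X)\to\mathcal F$. Lemma 5.4 gives
$$U_1U_2=U_2U_1,\qquad U_j^*\Pi(f)U_j=\Pi(f\circ T_j).$$

The maps $\iota_n$ need not be injective, but (5.1) shows that $\|\Pi(f)\|=\lim_n\|\varrho^{(n)}(f)\|$ for Lipschitz $f$. There is a positive balanced weight at each level, so every tile occurs in some generator. Hence $\|\varrho^{(n)}(f)\|\ge\max_a|f(x_a)|$, and this tends to $\|f\|$. Thus $\Pi$ is isometric.

Finally, let $z_1,z_2$ be the coordinates on $\mathbb T^2$. The assignments $f\mapsto\Pi(f)\otimes1$ and $u_j\mapsto U_j\otimes z_j$ define a homomorphism $\mathcal A\to\mathcal F\otimes C(\mathbb T^2)$. Its composition with integration over $\mathbb T^2$ is the faithful map $\Pi\circ E$, so it is injective. As $\mathbb T^2$ is a quotient of the Cantor set, $\mathcal F\otimes C(\mathbb T^2)$ embeds unitally into an AF algebra. □

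## 6 Application to the AF-embedding problem

**Theorem 6.1.** *For every action of $\mathbb Z^2$ on a compact metric space $X$, the following are equivalent.*

1. *$C(X)\rtimes\mathbb Z^2$ embeds into an AF algebra.*
2. *$C(X)\rtimes\mathbb Z^2$ is quasidiagonal.*
3. *$C(X)\rtimes\mathbb Z^2$ is stably finite.*
4. *The action is surface recurrent.*
5. *The action has no Lyapunov form.*

**Proof.** The implications (1)⇒(2)⇒(3) hold for all unital $C^*$-algebras [BO, Chapter 7]. Theorem 4.5 gives (3)⇒(5), and Proposition 3.6 gives (4)⇒(5). If (5) holds, then by Proposition 3.9 the $L$-tiles of every cover carry a positive balanced weight, for every $L$. Remark 3.8 then gives (4), and Theorem 5.8 gives (1). □

For subshifts and other totally disconnected systems, the criterion takes a simpler form.

**Corollary 6.2.** *Let $X$ be totally disconnected. Then $C(X)\rtimes\mathbb Z^2$ embeds into an AF algebra if and only if every non-negative function of the form*
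$$g_1-g_1\circ T_1+g_2-g_2\circ T_2,\qquad g_1,g_2\in C(X,\mathbb Z),$$
*is zero.*

**Proof.** Such a function is the curl of $(g_2,-g_1)$. If it is non-zero, this pair is a Lyapunov form with $\Phi=1$. If there is no such non-zero function, Proposition 3.9 shows that the $L$-tiles of every clopen partition carry a positive balanced weight. Theorem 5.8 then applies. □

The result also covers the twisted crossed products that describe planar solids in a constant magnetic field. Let $\mathcal A_\vartheta$ be defined like $\mathcal A$, but with $u_1u_2=e^{i\vartheta}u_2u_1$.

**Corollary 6.3.** *For every $\vartheta\in\mathbb R$, Theorem 6.1 holds with $\mathcal A_\vartheta$ in place of $C(X)\rtimes\mathbb Z^2$.*

**Proof.** Let $v_1,v_2$ generate the rotation algebra $\mathcal R_{\vartheta'}$. The map $f\mapsto f\otimes1$, $u_j\mapsto u_j\otimes v_j$ embeds $\mathcal A_{\vartheta+\vartheta'}$ into $\mathcal A_\vartheta\otimes\mathcal R_{\vartheta'}$, since it intertwines the faithful expectations. Every rotation algebra embeds unitally into an AF algebra. For irrational rotations this is [PV], and for rational ones the algebra embeds into matrices over $C(\mathbb T^2)$.

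Tensoring with a unital AF algebra preserves AF-embeddability and stable finiteness, and both properties pass to subalgebras. So neither depends on $\vartheta$. Quasidiagonality lies between the two. □

**Remark 6.4.** An invariant probability measure of full support excludes Lyapunov forms, since every curl has integral zero. Theorem 6.1 thus recovers the existence of an AF embedding in Lin's theorem for $\mathbb Z^2$, although it does not provide a simple target algebra. The proof is specific to two generators, because it fills only loops in unitary groups. We make no claim about $\mathbb Z^k$ for $k\ge3$, where higher homotopy groups enter. ◇
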